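# Oscillatory Motions Are Nowhere Dense in Three-Body Problems with Two Degrees of Freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolmogorov conjectured that the oscillatory motions of the three-body problem have measure zero. We prove the topological counterpart, that they are nowhere dense, in three cases: the Sitnikov problem with any eccentricity, the spatial isosceles problem for almost all masses and levels of the integrals, and the planar circular restricted problem with any mass ratio and large Jacobi constant. The proof shows that a connected set of orbits without hyperbolic escape can reach a great distance only by passing, as a whole, through a Poincaré surface of small area.

## 1 Introduction

The basic example is Sitnikov's equation

$$\ddot z=-\frac{z}{(z^2+a(t)^2)^{3/2}},\qquad a=\tfrac12(1-e\cos u),\qquad t=u-e\sin u. \tag{1.1}$$

It describes a massless body on the symmetry axis of two equal primaries, whose orbits have eccentricity $e$. In Chazy's classification [Ch], the future of a motion is bounded, hyperbolic, parabolic or *oscillatory*. The last term means that $\limsup|z|=\infty$ while $\liminf|z|<\infty$.

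Sitnikov [Si] found the first oscillatory motions. Alekseev [Al1] and Moser [Mo] described them by symbolic dynamics. They also occur in the isosceles problem with three positive masses [Al1, Moe]. For the planar circular restricted problem they were obtained by Llibre and Simó [LS], and for all mass ratios by Guardia, Martín and Seara [GMS].

Much less is known about how many there are. A conjecture attributed to Kolmogorov says that they have measure zero (see [Al2, GK]). Gorodetski and Kaloshin [GK] showed that they can have full Hausdorff dimension. To our knowledge, it has not even been excluded that they are generic in some open set, or fill one.

Here we settle this topological question for the three models above, in the parameter ranges of Theorem 2.3. Every oscillatory motion is a limit of hyperbolic ones, and an open dense set of motions is bounded or hyperbolic. We do not prove the conjecture about measure, and we do not treat more than two degrees of freedom.

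The proof has two ingredients.

The first is the rapid winding of the phase of the primaries during a long excursion, familiar from [Si, Al1, Mo]. One arrival phase leads to escape in the future, and one departure phase to escape in the past. On a connected set of orbits that avoids both, the height of the excursion must therefore be almost constant.

The second is to bound the size of a set of orbits by the area of small Poincaré surfaces that it has to cross. Fleischer and Knauf [FK] use this technique for collision orbits, which are wandering. Oscillatory orbits may be recurrent, and connectedness takes over the role of the wandering property.

Section 2 defines admissible flows and states the results. Section 3 collects estimates near infinity. The Poincaré surfaces are introduced in Section 4, and Section 5 proves the general Theorem 2.2. Section 6 constructs the parabolic orbits. Sections 7 and 8 show that the three models are admissible.

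**Notation.** The letter $C$ denotes positive constants that depend only on the flow and may differ from line to line. Angles lie in $S^1=\mathbb R/2\pi\mathbb Z$.

## 2 Statement of the Main Result

Let $\Phi$ be a smooth flow on a three-manifold $M$ that preserves a smooth volume. Surfaces transverse to the flow carry the flux measure, which is preserved by Poincaré maps. We call it *area* and write it as $|\cdot|$.

Let $r:M\to[0,\infty)$ be continuous. A half-orbit *escapes* if $r\to\infty$ along it. It is then *parabolic* if $\dot r\to0$ and *hyperbolic* otherwise. We write $\mathrm{Par}^\pm$ and $\mathrm{Hyp}^\pm$ for the sets of points with such a future ($+$) or past ($-$). The set $\mathrm{Osc}$ consists of the points whose forward orbit has unbounded $r$ but does not escape.

**Definition 2.1.** The flow is *admissible* if the following holds for some $C_0>0$ and $R>2C_0$.

- **(A1) Keplerian end.** On $\{r\ge R\}$ the function $r$ is smooth, and $y:=\dot r$ satisfies $|\dot y+r^{-2}|\le C_0r^{-3}$. The region $\mathcal N:=\{r\ge R,\ y^2\le3/r\}$ has global coordinates $(r,y,\theta)$, in which it is the product of this planar domain with $S^1$. On $\mathcal N$ the volume has bounded density, and $\dot\theta=1+O(1/r)$. There is a time-reversing involution of $M$ that preserves $r$ and acts on $\mathcal N$ by $(r,y,\theta)\mapsto(r,-y,-\theta)$.

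- **(A2) Section.** There is a transverse surface $\Sigma\subset\{r<R\}$, without boundary and closed in $M$. Every half-orbit that misses $\Sigma$ escapes. Every orbit segment that runs through $\{r<R\}$ and has both ends on $\{r=R\}$ meets $\Sigma$. The domain of the first return map $P$ of $\Sigma$ has finite area.

- **(A3) Uniqueness of parabolic orbits.** For each $\theta$, at most one point $(R,y,\theta)$ has a parabolic forward orbit contained in $\{r\ge R\}$.

- **(A4) Splitting.** $\mathrm{Par}^-\cap\mathrm{Hyp}^+\ne\emptyset$.

**Theorem 2.2.** *For an admissible flow there is a constant $C$ with the following property. If $D\subset\Sigma$ is open, connected and disjoint from $\mathrm{Hyp}^+$, then*

$$\sup_{t\in\mathbb R}\,r(\Phi_t(x))\le C\,|D|^{-1/2}\qquad(x\in D).\tag{2.1}$$

*The set $\mathrm{Hyp}^+$ is open, and all orbits outside its closure are bounded. In particular, $\mathrm{Osc}$ lies in the nowhere dense set $\partial\,\mathrm{Hyp}^+$.*

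We now describe the models.

**The isosceles problem.** Two bodies of mass $(1-\varepsilon)/2$ move symmetrically about an axis, at distance $a$ from it. A body of mass $\varepsilon\in[0,1)$ moves on the axis, at height $z$ above them. With $m:=(1-\varepsilon)/8$ and $\rho:=(z^2+a^2)^{1/2}$,

$$\ddot z=-\frac z{\rho^3},\qquad \ddot a=\frac{c^2}{a^3}-\frac m{a^2}-\frac{\varepsilon a}{\rho^3}.\tag{2.2}$$

Here $c$ is proportional to the angular momentum. The energy integral is

$$B+\varepsilon\Big(\frac{\dot z^2}2-\frac1\rho\Big)=B_*,\qquad B:=\frac{\dot a^2}2+\frac{c^2}{2a^2}-\frac ma .\tag{2.3}$$

We take $B_*=-m^{2/3}/2$ and $c^2=m^{4/3}(1-e^2)$, with $e\in(0,1)$. The Kepler ellipse $B=B_*$ then has period $2\pi$ and eccentricity $e$. For $\varepsilon>0$ these are, up to scaling, all levels of negative energy and non-zero angular momentum that allow hyperbolic escape. For $\varepsilon=0$ we recover (1.1).

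**The planar circular restricted problem.** Primaries of masses $\mu$ and $1-\mu$ rotate at unit distance with unit angular velocity. Let $(r,\alpha)$ be inertial polar coordinates of a massless body, and put $\theta:=t-\alpha$, $y:=\dot r$ and $G:=r^2\dot\alpha$. Its energy is

$$H=\frac{y^2}2+\frac{G^2}{2r^2}-U,\qquad U=\frac1r+W(r,\theta),$$

where $W$ is even in $\theta$ and $\partial_r^j\partial_\theta^lW=O(r^{-3-j})$. We fix a large value $J$ of the Jacobi integral $G-H$. On this level $r^2/2+U\ge J$, so an orbit stays either in $\{r<2\}$ or in the *outer region* $\{r\ge\sqrt J\}$. Only the outer region can contain oscillatory motions.

**Theorem 2.3.** *In each of the following three-manifolds the oscillatory motions are nowhere dense, and an open dense subset consists of motions with bounded or hyperbolic future:*

1. *the extended phase space of the Sitnikov problem, for every $e\in(0,1)$;*
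2. *the level (2.3) of the isosceles problem, for all $(\varepsilon,e)\in(0,1)^2$ outside a relatively closed set of measure zero;*
3. *the outer region of the planar circular restricted problem, for every $\mu\in(0,\frac12]$ and all $J\ge J_0(\mu)$.*

## 3 Motion Near Infinity

In this section we assume (A1)–(A3). On $\{r\ge R\}$ we have

$$-\tfrac32r^{-2}<\dot y<-\tfrac12r^{-2},\tag{3.1}$$

so $r$ is strictly concave in time there. An outgoing orbit therefore either escapes monotonically or reaches the transverse surface of *apocenters*

$$A:=\{y=0,\ r>R\}.$$

Consider an orbit that falls from an apocenter of height $Z$, or rises to it. Integrating (A1) with respect to $r$, and using $\int_r^Zs^{-3}ds\le r^{-1}(r^{-1}-Z^{-1})$, we get

$$\Big|\frac{y^2}2-\Big(\frac1r-\frac1Z\Big)\Big|\le\frac{C_0}r\Big(\frac1r-\frac1Z\Big)\qquad(R\le r\le Z).\tag{3.2}$$

The same holds with $Z=\infty$ on the final branch of a parabolic orbit. All these arcs thus lie in $\mathcal N$.

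**Lemma 3.1.**

1. *Every orbit meets $\Sigma$.*
2. *Points with $r\ge R$, $y>0$ and $y^2\ge3/r$ belong to $\mathrm{Hyp}^+$. The sets $\mathrm{Hyp}^\pm$ are open.*
3. *The sets $\mathrm{Par}^\pm\cap\Sigma$ have area zero.*

**Proof.** 1. An orbit missing $\Sigma$ escapes in both time directions, so $r$ attains a minimum on it. By (3.1) this minimum is less than $R$, contradicting (A2).

2. By (3.1), $y^2-3/r$ increases strictly while $y>0$. This proves the first claim. Conversely, a hyperbolic orbit eventually enters the open set $\{r>R,\ y>0,\ y^2>3/r\}$. The claim for $\mathrm{Hyp}^-$ follows by reversibility.

3. The points at which parabolic orbits leave $\{r<R\}$ for the last time have area zero, by (A3) and Fubini's theorem. Countably many images of this set under local Poincaré maps cover $\mathrm{Par}^+\cap\Sigma$. The same applies to $\mathrm{Par}^-$. $\square$

The next lemma is the classical argument against capture, which goes back to Schwarzschild [Sc].

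**Lemma 3.2.** *Let $D\subset\Sigma$ be open and disjoint from $\mathrm{Hyp}^+$. Then almost every point of $D$ returns to $\Sigma$ infinitely often, and $D$ is disjoint from $\mathrm{Hyp}^-$.*

**Proof.** Let $K\subset\Sigma$ consist of the points with infinitely many future returns. By (A2) and Lemma 3.1, $|D\setminus K|=0$. We have $|K|<\infty$ and $P(K)\subset K$, and $P$ is injective and preserves area. Hence $|K\setminus P^n(K)|=0$ for all $n$, so almost every point of $K$ has infinitely many past returns. The open set $D\cap\mathrm{Hyp}^-$ therefore has area zero and is empty. $\square$

The orbit through an apocenter left $\{r=R\}$ at a *departure angle* $\varphi_-$ and comes back to it at an *arrival angle* $\varphi_+$. We lift both to real numbers by continuing $\theta$ along the orbit. Their difference does not depend on the lift, and both can be lifted continuously along paths in $A$.

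**Lemma 3.3 (Winding).** *For apocenters of height $Z\ge2R$,*

$$\varphi_+-\varphi_-=\frac\pi{\sqrt2}Z^{3/2}+O(Z^{1/2}).$$

**Proof.** By (A1) and (3.2), each of the two branches contributes

$$\int_R^Z\frac{1+O(1/r)}{\sqrt{2(1/r-1/Z)}}\,dr .$$

The claim follows from

$$\int_0^Z\frac{dr}{\sqrt{2(1/r-1/Z)}}=\frac{\pi Z^{3/2}}{2\sqrt2},\qquad\int_0^Z\frac{dr}{r\sqrt{2(1/r-1/Z)}}=\frac{\pi Z^{1/2}}{\sqrt2},$$

since the interval $[0,R]$ contributes $O(1)$. $\square$

**Lemma 3.4.** *Suppose an orbit in $\mathrm{Par}^-$ first reaches $\{r=R\}$ at $(R,y_0,\theta_0)$. If orbits falling from heights $Z_j\to\infty$ arrive at $(R,y_j,\theta_0)$, then $y_j\to y_0$.*

**Proof.** The $y_j$ are bounded, and the durations of the falls tend to infinity. So the backward orbit of any limit point stays in the closed set $\mathcal N\cap\{y\le0\}$. By (3.1) it escapes, and it is parabolic because $y^2\le3/r$. By (A3) and reversibility, the limit point is $(R,y_0,\theta_0)$. $\square$

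## 4 The Poincaré Surfaces and Their Area

From now until the end of Section 5 the flow is admissible. For a constant $b$ fixed below and large $Z$, our surfaces are the bands

$$A_Z:=\{x\in A\ :\ |r(x)-Z|<b\}.$$

The flux through $A$ is at most $C|\dot y|\,dr\,d\theta$. Hence

$$|A_Z|\le CZ^{-2}.\tag{4.1}$$

**Proposition 4.1.** *There are $b>0$ and $Z_1>R+b$ such that every path in $A\setminus(\mathrm{Hyp}^+\cup\mathrm{Hyp}^-)$ that starts at a height $Z\ge Z_1$ remains in $A_Z$.*

**Proof.** Choose an orbit in $\mathrm{Par}^-\cap\mathrm{Hyp}^+$, and let $\theta_*$ be the angle at which it first reaches $\{r=R\}$. By Lemma 3.4 and openness of $\mathrm{Hyp}^+$, there is $Z_0\ge2R$ such that every apocenter of height at least $Z_0$ with $\varphi_+\equiv\theta_*$ lies in $\mathrm{Hyp}^+$. By reversibility, those with $\varphi_-\equiv-\theta_*$ lie in $\mathrm{Hyp}^-$.

Put $Z_1:=2\max(b,Z_0)$. Suppose the path leaves $A_Z$, and stop it when it first reaches a height $Z\pm b$. Until then its heights lie in $[Z/2,2Z]$, hence are at least $Z_0$. So $\varphi_+$ avoids $\theta_*+2\pi\mathbb Z$, and $\varphi_-$ avoids $-\theta_*+2\pi\mathbb Z$. Each of them changes by less than $2\pi$. Lemma 3.3 gives

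$$2bZ^{1/2}\le\frac\pi{\sqrt2}\big|(Z\pm b)^{3/2}-Z^{3/2}\big|\le4\pi+CZ^{1/2},$$

with $C$ independent of $b$. This is false if $b$ is large. $\square$

## 5 Passing Through the Poincaré Surfaces

For $x\in\Sigma$, let $h(x)\in[0,\infty]$ be the supremum of $r$ on the forward orbit up to its next visit to $\Sigma$. By (A2), $h(x)=\infty$ exactly if there is no further visit.

The function $h$ is continuous. At returning points this holds because $\Sigma$ is closed and transverse, so that the return time is continuous. Near a point that does not return, orbits follow an escaping orbit for a long time without meeting $\Sigma$, so $h$ is large.

If $R<h(x)<\infty$, then by (A2) and (3.1) the orbit meets $A$ exactly once before it returns, at height $h(x)$. This defines an injective, area-preserving Poincaré map

$$\pi_A:\{R<h<\infty\}\to A.$$

**Proposition 5.1.** *Let $D\subset\Sigma$ be non-empty, open, connected and disjoint from $\mathrm{Hyp}^+$. Then every point of $D$ returns to $\Sigma$. If $h(x)=Z\ge Z_1$ for some $x\in D$, then $\pi_A$ maps all of $D$ into $A_Z$.*

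**Proof.** By Lemma 3.2, $D$ is also disjoint from $\mathrm{Hyp}^-$.

Suppose $h(x)=Z\in[Z_1,\infty)$, and take a path in $D$ starting at $x$. As long as $|h-Z|\le b$ on it, $\pi_A$ maps it to a path in $A\setminus(\mathrm{Hyp}^+\cup\mathrm{Hyp}^-)$. By Proposition 4.1, the value $|h-Z|=b$ is never reached. Since $D$ is path-connected, $\pi_A(D)\subset A_Z$.

By Lemma 3.2, $h$ takes a finite value on $D$. If it also took the value $\infty$, it would take a finite value $Z\ge Z_1$. Then $h<Z+b$ on $D$, a contradiction. $\square$

**Proof of Theorem 2.2.** By Proposition 5.1 and induction, every $P^n$ is defined on $D$. The sets $P^n(D)$ are open, connected, disjoint from $\mathrm{Hyp}^+$, and have area $|D|$.

Let $x\in D$ and $Z:=h(P^nx)$. If $Z\ge Z_1$, Proposition 5.1 and (4.1) give

$$|D|=|\pi_A(P^n(D))|\le CZ^{-2}.$$

If $Z<Z_1$, then $Z^2|D|\le C$ as well, because the domain of $P$ has finite area. This proves (2.1) for $t\ge0$. As $D$ is disjoint from $\mathrm{Hyp}^-$, the same argument for the reversed flow covers $t\le0$.

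By Lemma 3.1, $\mathrm{Hyp}^+$ is open, and every orbit outside $\overline{\mathrm{Hyp}^+}$ meets a component of $\Sigma\setminus\overline{\mathrm{Hyp}^+}$. By (2.1) it is bounded. $\square$

## 6 The Parabolic Orbits

McGehee [McG] proved that parabolic orbits form analytic manifolds. We need a version with parameters, and include a proof.

In our models, outgoing orbits obey equations

$$\frac{dk}{dr}=f(r,k,\theta;p),\qquad\frac{d\theta}{dr}=g(r,k,\theta;p),\tag{6.1}$$

where $k=y^2/2-1/r+O(r^{-2})$ and $p$ is a parameter. The functions $f$ and $g$ are real for real arguments. For large $r$ and some $\delta>0$, they are holomorphic in $|k|\le\delta/r$, in $|\operatorname{Im}\theta|\le\delta$, and in $p$ near a given real value. They satisfy

$$|f|\le C_1r^{-4},\qquad|g|\le Cr^{1/2},\qquad|g(r,0,\theta;p)-g_0(r)|\le Cr^{-3/2},\tag{6.2}$$

with a real function $g_0$.

**Lemma 6.1.** *Assume (A1), (6.1) and (6.2), and let $R$ be large. For each $\theta_0$ there is exactly one outgoing parabolic orbit in $\{r\ge R\}$ with $\theta(R)=\theta_0$. Its initial value $k(R)$ is real-analytic in $(\theta_0,p)$.*

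**Proof.** Write $\theta(r)=\theta_0+\int_R^rg_0+\vartheta(r)$, and consider the equations

$$k(r)=-\int_r^\infty f,\qquad\vartheta(r)=\int_R^r(g-g_0)\tag{6.3}$$

for $|\operatorname{Im}\theta_0|<\delta/4$. We work on the set $\mathcal B$ of continuous functions with $|k|\le C_1r^{-3}$ and $|\vartheta|\le\delta/4$. There Cauchy's estimates give

$$|f_k|\le Cr^{-3},\quad|f_\theta|\le Cr^{-4},\quad|g_k|\le Cr^{3/2},\quad|g-g_0|+|g_\theta|\le Cr^{-3/2}.$$

So for large $R$ the right-hand sides of (6.3) map $\mathcal B$ to itself. They are Lipschitz with constant $CR^{-1/4}$ in the norm $R^{-1/4}\sup r^3|k|+\sup|\vartheta|$. The unique fixed point is holomorphic in $(\theta_0,p)$. For real data it is a parabolic orbit.

Conversely, a parabolic orbit has $k=O(r^{-2})$ by (3.2). Hence it satisfies (6.3) and lies in $\mathcal B$. $\square$

**Remark 6.2.** The parabolic points in $\{r=R,\ y>0\}\cap\mathcal N$ thus form a graph over $S^1$. Every other point either reaches an apocenter or escapes monotonically and hyperbolically. Both conditions are open. The first holds for small $y$ by (3.1), and the second holds for $y^2=3/R$. So the points below the graph reach an apocenter, and those above it are hyperbolic.

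## 7 The Sitnikov and Isosceles Problems

Let $M$ be the level (2.3) with the invariant curve $\{z=\dot z=0\}$ removed and with $(z,\dot z)$ identified with $(-z,-\dot z)$. Neither change affects the assertions of Theorem 2.3. We put $r:=|z|$, $\Sigma:=\{z=0\}$ and $p:=(\varepsilon,e)$.

**Lemma 7.1.** *Conditions (A1)–(A3) hold for all $p\in[0,1)\times(0,1)$, and $R$ can be chosen locally independent of $p$.*

**Proof.** By (2.3), $B-\varepsilon/a\le B_*<0$. So $a$ stays in a compact subinterval of $(0,\infty)$, the flow is complete, and $\dot y=-r^{-2}+O(r^{-4})$.

On $\mathcal N$ we have $B=B_*+O(1/r)$. Near the non-circular ellipse $B=B_*$, the energy $B$ and the mean anomaly $\theta$ are coordinates on the $(a,\dot a)$-plane, analytic also in $p$. With $k:=y^2/2-1/r$, equations (2.3) and (2.2) give

$$B=B_*-\varepsilon k+O(r^{-3}),\qquad\dot\theta=1+O(|k|+r^{-3}).$$

The Liouville density in $(r,y,\theta)$ is $1+O(1/r)$. Reversing the velocities is the required involution. This proves (A1).

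Equations (6.1) and (6.2) hold with

$$f=r^{-2}-r\rho^{-3},\qquad g=\dot\theta\,(2k+2/r)^{-1/2},\qquad g_0=(r/2)^{1/2}.$$

So Lemma 6.1 gives (A3).

Between visits to $\Sigma$ the function $|z|$ is concave, and $\frac{d^2}{dt^2}|z|$ is bounded away from zero when $|z|$ lies in a compact subset of $(0,\infty)$. This gives the two conditions on orbits in (A2). For $\varepsilon>0$, the area of $\Sigma$ is proportional to that of a bounded region of the $(a,\dot a)$-plane. For $\varepsilon=0$, the area form is $v\,dv\,d\theta$ with $v=|\dot z|$, and points with $v^2>2/\min a$ do not return. So the domain of $P$ has finite area. $\square$

Splitting of the parabolic manifolds of (1.1) has been studied in [Mo] and [GP]. The weak form (A4) has a short proof that covers all eccentricities.

**Proposition 7.2.** *The Sitnikov problem satisfies (A4) for every $e\in(0,1)$.*

**Proof.** Put $a_\pm:=(1\pm e)/2$, and for $\beta>0$ let

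$$E_\beta:=\tfrac12\dot z^2-(z^2+\beta^2)^{-1/2}.$$

The derivative $\dot E_\beta$ has the sign of $z\dot z\,(a-\beta)$. Moreover

$$\partial_\beta E_\beta=w(z,\beta):=\frac\beta{(z^2+\beta^2)^{3/2}}\le\frac2{3\sqrt3\,z^2}<\frac{0.385}{z^2}.\tag{7.1}$$

As long as $E_\beta\ge0$ for some $\beta\le1$, we have $|\dot z|\ge\sqrt2\,(1+z^2)^{-1/4}$. The passage between $|z|=0$ and $|z|=\zeta$ then takes at most $T(\zeta):=(\zeta+\zeta^3/12)/\sqrt2$. We will use

$$T(1)<0.77,\qquad T(4/3)<1.09,\qquad T(5/2)<2.7.\tag{7.2}$$

We label times by $u$, and consider the solutions with $z=0$ and $\dot z=v>0$ at $u=\pi/2$. For large $v$ they have no earlier zero, since $E_{a_-}>0$. For small $v$ they have one, since $E_{a_+}<0$. Let $v_0$ be the infimum of the $v$ without an earlier zero. Having an earlier zero is an open condition, and so is having a hyperbolic past without one. Hence the solution with $v=v_0$ comes monotonically and parabolically from $z=-\infty$. We show that its future is hyperbolic.

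*The approach.* For $u\le\pi/2$ the function $E_{a_+}$ increases from the limit $0$, so $E_{a_+}\ge0$. The time from $u=-\pi/2$ to $u=\pi/2$ is $\pi-2e>1.14$. By (7.2), $|z|\ge4/3$ at $u=-\pi/2$. There (7.1) gives

$$E_{1/2}\ge-\frac e2\cdot0.385\cdot\frac9{16}>-0.11\,e.$$

*The gain.* On $[-\pi/2,\pi/2]$ we have $a\le1/2$, so $E_{1/2}$ increases. We claim that

$$E_{1/2}\ge0.03\,e\quad\text{at }u=\pi/2.\tag{7.3}$$

We may assume $E_{1/2}\le0.05$ at $u=\pi/2$. Then $\dot z^2\le4.1$ on the whole interval. Put $u_1:=\pi/2-0.2$. Since $dt\le du$ here, $|z(u_1)|\le0.405$. The time from $-u_1$ to $\pi/2$ exceeds $0.94$, so $|z(-u_1)|\ge1$.

On $[-u_1,u_1]$ we have $a\le a_1:=(1-e\sin0.2)/2$, so $E_{a_1}$ increases. The increment of $E_{1/2}$ on this interval is therefore at least

$$\int_{a_1}^{1/2}\big(w(z(u_1),\beta)-w(z(-u_1),\beta)\big)\,d\beta\ \ge\ 0.099\,e\,(1.87-0.385)>0.14\,e.$$

Here we used $w(0.405,\beta)\ge w(0.405,0.5)>1.87$ for $\beta\in[0.4,0.5]$. This proves (7.3).

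*The departure.* On $[\pi/2,3\pi/2]$ we have $a\ge1/2$. So $E_{1/2}$ keeps increasing and $\dot z$ stays positive. This interval lasts longer than $\pi$, so $z\ge5/2$ at its end. There

$$E_{a_-}\ge0.03\,e-\frac e2\cdot\frac{1/2}{(5/2)^3}=0.014\,e>0.$$

From then on $E_{a_-}$ increases, so the orbit is hyperbolic. $\square$

**Proposition 7.3.** *The set $X$ of those $p\in(0,1)^2$ for which (A4) fails is relatively closed and has measure zero.*

**Proof.** By Lemmas 6.1 and 3.1, (A4) is an open condition on $p\in[0,1)\times(0,1)$. So $X$ is relatively closed, and $X\ne(0,1)^2$ by Proposition 7.2. We show that $X$ is locally the zero set of an analytic function.

*Step 1: the discs of escape.* Let $\varepsilon>0$. For fixed $z$, the function $a\mapsto c^2/(2a^2)-m/a-\varepsilon/\rho$ has a single critical point, because $a^3$ times its derivative is increasing. Hence $\Sigma$ and $\{r=R,\ \pm y>0\}$ are open discs.

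Let $\Delta_-\subset\Sigma$ consist of the points without an earlier visit to $\Sigma$, and $\Delta_+$ of those without a later one. By Lemma 6.1 and Remark 6.2, these are closed topological discs. Their boundaries $\Gamma_\pm$ lie in $\mathrm{Par}^\pm$, and their interiors lie in $\mathrm{Hyp}^\pm$.

Let $\nu(x)\le\infty$ be the number of later visits of $x\in\Sigma$. The function $\nu$ is lower semicontinuous, and it is locally constant on $\mathrm{Hyp}^+$.

*Step 2: for $p\in X$, $\nu$ is constant on the interior of $\Delta_-$.* By Lemma 3.2, the minimum $n$ of $\nu$ on this interior is finite. By reversibility, the interior contains no point of $\mathrm{Par}^+$. So the set where $\nu=n$ is both closed and open in it, and $\nu=n$ throughout. Semicontinuity gives $\nu\le n$ on $\Gamma_-$. As $p\in X$, it follows that $\Gamma_-\subset\mathrm{Par}^+$.

*Step 3: for $p\in X$, $P^n(\Gamma_-)=\Gamma_+$.* Let $l$ and $L$ be the minimum and maximum of $\nu$ on $\Gamma_-$, and suppose $l<L$. Then there is an arc $\sigma:[0,1]\to\Gamma_-$ with $\nu>l$ on $\sigma([0,1))$ and $\nu(\sigma(1))=l$.

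As $s\to1$, the height of the excursion following $P^l\sigma(s)$ tends to infinity, while its departure angle converges. By Lemma 3.3, its arrival angle tends to infinity. Choose $x\in\Gamma_-$ with $\nu(x)=L$. By Lemma 3.4 there are $s_j\to1$ with $P^{l+1}\sigma(s_j)\to x$. For large $j$ this gives $\nu(\sigma(s_j))\ge l+1+L$, a contradiction.

So $l=L$. The map $P^l$ embeds $\Delta_-$ in the disc $\Sigma$ and sends $\Gamma_-$ into, hence onto, $\Gamma_+$. By the Jordan curve theorem $P^l(\Delta_-)=\Delta_+$, and so $l=n$.

*Step 4: conclusion.* Let $p_0\in X$, with associated number $n$. For $p$ near $p_0$, follow the parabolic orbit that enters $\{r<R\}$ at angle $\theta$. After $n+1$ visits to $\Sigma$ it crosses $\{r=R\}$ outwards. Let $F(\theta,p)$ be the difference between its value of $k$ there and the parabolic value at the same angle. By Lemma 6.1, $F$ is real-analytic.

If $F(\cdot,p)\equiv0$, then $\mathrm{Par}^-\subset\mathrm{Par}^+$ and $p\in X$. Conversely, let $p\in X$ be near $p_0$. An orbit in $\mathrm{Hyp}^-\cap\mathrm{Hyp}^+$ with exactly $n+1$ visits persists from $p_0$ to $p$. So $p$ has the same number $n$, and $F(\cdot,p)\equiv0$ by Step 3.

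Thus near $p_0$ the set $X$ is the zero set of $p\mapsto\int F^2\,d\theta$. It follows that the interior of $X$ is relatively closed in $(0,1)^2$. Since $X\neq(0,1)^2$, this interior is empty. None of the local analytic functions vanishes identically, so $X$ has measure zero. $\square$

Together with Theorem 2.2, this proves parts 1 and 2 of Theorem 2.3.

## 8 The Planar Circular Restricted Problem

The equations of motion are

$$\dot r=y,\qquad\dot y=G^2r^{-3}+U_r,\qquad\dot\theta=1-Gr^{-2},\qquad\dot G=\dot H=-W_\theta.$$

We work in the outer region, with $J$ large, and use the following published result.

**Theorem (Guardia, Martín, Seara [GMS]).** *For every $\mu\in(0,\frac12]$ and all sufficiently large $J$, the manifolds of forward and of backward parabolic orbits have a transverse intersection in the level $G-H=J$.*

**The phase space.** Put $s:=r/J^2$, $\eta:=Jy$ and $\mathcal E:=J^2H$. If $\mathcal E\le2$, then $G=J+O(1)$, and the inequality $G^2/(2r^2)\le H+U$ gives $s\ge1/4$. With primes denoting derivatives with respect to $t/J^3$, we have in the outer region

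$$(s^2)''=J^2(4H+4U+2rU_r)\ge4\mathcal E,\qquad|\mathcal E'|\le CJ^{-1}s^{-3},$$

with $C$ independent of $J$. On a time interval where $1\le\mathcal E\le2$, the first inequality bounds the integral of $s^{-3}$. So $\mathcal E$ changes there by $O(1/J)$.

Let $M'$ be the union of the orbits on which $\mathcal E<1$ at some time. It is open and invariant, and $\mathcal E<2$ on it. All other orbits in the outer region are hyperbolic, since $(s^2)''\ge4$ on them. It therefore suffices to consider $M'$.

On $M'$ the variables $(s,\eta,\theta)$ are coordinates, and $\dot\theta=1+O(J^{-3})$. In the time $\tau:=\theta/J^3$, the pair $(s,\eta)$ obeys Hamilton's equations for the function $\mathcal E(s,\eta,\theta)$ defined by

$$\mathcal E=\frac{\eta^2}2+\frac{(1+J^{-3}\mathcal E)^2}{2s^2}-\frac1s-J^2W(J^2s,\theta).$$

Up to $O(J^{-3})$ in the $C^2$ norm in $(s,\eta)$, this is the Kepler Hamiltonian $\mathcal E_0:=\eta^2/2+1/(2s^2)-1/s$.

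**The section.** Start at $\theta=0$ with $\eta=0$ and $s\in[1-1/J,\,1+1/J]$. For the two endpoints of this interval, $\eta$ has opposite signs at $\theta=\pi$. So some solution has $\eta=0$ at both $\theta=0$ and $\theta=\pi$. By reversibility it is a $2\pi$-periodic solution $(s_0(\theta),\eta_0(\theta))=(1,0)+O(1/J)$.

Let $M$ be $M'$ without this orbit, and let $\Sigma:=M\cap\{s=s_0(\theta)\}$. This surface is closed in $M$ and has finite area. It is transverse to the flow because $\partial_\eta^2\mathcal E>0$.

The Hessian of $\mathcal E_0$ at $(1,0)$ is the identity. Fix a small closed disc $Q$ around $(1,0)$ on which the Hessian of $\mathcal E$ is at least $\frac12$ for all large $J$. While an orbit is in $Q$, the vector $(s-s_0,\eta-\eta_0)$ turns with angular speed at least $\frac12$. So the orbit cannot stay in $Q$ for a $\tau$-time longer than $2\pi$ without meeting $\Sigma$.

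The flow of $\mathcal E_0$ on $\{\mathcal E_0\le3\}$ has the following two properties.

- From every point with $s\le4$ outside the interior of $Q$, it crosses $s=1$ transversally or reaches $s>4$.
- From every point with $s=2$ and $\eta\le0$, it reaches $s<1$ before $s=3$.

Both sets of initial points are compact. So for large $J$, no half-orbit in $M$ stays in $\{s\le4\}$ without meeting $\Sigma$, and an orbit that falls to $s=2$ meets $\Sigma$ before it reaches $s=4$. On $\{s\ge2\}$ we have $\dot y\le-r^{-2}/3$. Together with reversibility, these facts give (A2) for every $R\ge4J^2$.

**The remaining conditions.** On $M$ the function $G$ is bounded, and the invariant volume is $dr\,dy\,d\theta/\dot\theta$. Hence (A1) holds for large $R$.

Put $k:=H+W$, so that $G=J+k-W$ and $y=(2k+2/r-G^2/r^2)^{1/2}$ on outgoing orbits. Then (6.1) holds with

$$f=W_r-\frac{GW_\theta}{r^2y},\qquad g=\frac{1-Gr^{-2}}y.$$

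For large $r$, the bounds on $W$ remain valid in a complex strip in $\theta$. So (6.2) holds, with $g_0$ obtained from $g$ by setting $k=W=0$. Lemma 6.1 gives (A3).

By the theorem of [GMS], a curve in $\mathrm{Par}^-\cap\{r=R,\ y>0\}$ crosses the outgoing parabolic graph transversally. It therefore contains points above this graph, and these lie in $\mathrm{Hyp}^+$ by Remark 6.2. This is (A4). Theorem 2.2 now gives part 3 of Theorem 2.3. $\square$
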